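# Totally disconnected locally compact groups that are locally linear over valued fields or profinite rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caprace and Stulemeijer described the totally disconnected locally compact groups with a compact open subgroup that is linear over a local field. We prove a structure theorem in which the local field is replaced by any valued field or any Noetherian profinite ring, of arbitrary characteristic and Krull dimension. If such a group is non-discrete, compactly generated and topologically simple, it is algebraic over a local field. The main tool is a rigidity theorem for compact Zariski dense subgroups. It also shows that no non-abelian free pro-$p$ group is linear over a commutative profinite ring.

## 1. Introduction

A topological group is **linear over** a commutative topological ring $A$ if it has a continuous injective homomorphism to some $GL_n(A)$. A **valued field** is a field topologised by an absolute value. Profinite rings are always commutative. As in [CS], a **topologically simple algebraic group over a local field** is a group $\mathbf H(k)/Z$, where $k$ is a non-Archimedean local field, $\mathbf H$ is absolutely simple, simply connected and isotropic, and $Z$ is the centre. A group is **locally solvable** if it has a solvable open subgroup, and **residually discrete** if its open normal subgroups intersect trivially. We abbreviate "totally disconnected locally compact" to t.d.l.c.

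**Theorem 1.1.** *Let $G$ be a t.d.l.c. group with a compact open subgroup $U$ that is linear over $A$. Assume one of the following:*

- *(a) $A$ is a finite product of valued fields;*
- *(b) $A$ is a Noetherian profinite ring;*
- *(c) $A$ is any profinite ring, and $U$ is a topologically finitely generated pro-$p$ group.*

*Then $G$ has closed characteristic subgroups*
$$\{1\}\unlhd R\unlhd S\unlhd G_1\unlhd G$$
*with the following properties.*

- *(i) $R$ is locally solvable.*
- *(ii) $S/R$ is the direct product of finitely many (possibly zero) topologically simple algebraic groups over local fields.*
- *(iii) $G_1/S$ is residually discrete.*
- *(iv) $G_1$ is open in $G$, and $G_1/R$ is linear over a finite product of valued fields.*

Caprace and Stulemeijer [CS, Theorem 1.1] treat the case where $A$ is a local field. Theorem 1.1 also covers $\mathbf C_p$, $\mathbf Z_p[[T_1,\dots,T_d]]$ and $\mathbf F_p[[T_1,\dots,T_d]]$, for example. Local fields no longer appear in the hypothesis, but they are still the only fields that occur in (ii). Over a local field, [CS] also produces compact hereditarily just-infinite factors. These need not exist in our setting (Example 5.3).

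Recall that Wesolek's class of **elementary** groups [W] is generated from profinite and discrete groups by extensions and directed unions of open subgroups.

**Corollary 1.2.** *Let $G$ be as in Theorem 1.1, and let $E$ be its largest elementary closed normal subgroup. Then $G/E$ has an open subgroup that is linear over a finite product of local fields. It contains $S/R$ as a closed normal subgroup with trivial centraliser and elementary quotient.*

**Corollary 1.3.** *Let $G$ be as in Theorem 1.1, non-discrete and topologically simple. Then either $G$ is locally solvable and not compactly generated, or $G$ is a topologically simple algebraic group over a local field.*

The argument of [CS] rests on Pink's description of compact linear groups over local fields [P], which does not apply to our rings. We replace it by Theorem 4.1. That theorem implies that a finitely generated, Zariski dense pro-$p$ subgroup of an adjoint simple group determines its character, up to a field isomorphism and a special isogeny. It has a further consequence.

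**Corollary 1.4.** *For every prime $p$, a non-abelian free pro-$p$ group is not linear over any profinite ring.*

This was conjectured by Lubotzky and Shalev [LS]. It was known over local fields [BL], for $2\times2$ matrices when $p\ne2$ [Zu], and for $2\times 2$ matrices in characteristic $2$ [BZ]. Zelmanov announced it for $p$ large compared with the size of the matrices [Ze].

Several ideas below come from earlier work. Successive approximation along a congruence filtration is used in [P] and [Zu], and [BZ] combines it with trace identities and Noetherian arguments. Lemma 3.2 is Razmyslov's trace ring argument. Related results over higher-dimensional rings are due to Jaikin-Zapirain [J], for just-infinite groups, and to Bellaïche [Be], in degree two. The passage from local to global structure follows the commensurator method of [BEW] and [CS]. Once we have reached a local field, we apply the theorem of [CS] itself.

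Theorem 1.1 is false as stated for general profinite rings (Example 5.4). We do not settle whether Corollary 1.3 holds for infinitely generated $U$ over every profinite ring, or for discontinuous representations.

## 2. Simple algebraic groups

### 2.1. The Lie algebra

Let $\mathbf H$ be a connected adjoint simple group over an algebraically closed field $k$. We regard $\mathbf H\le\operatorname{Aut}(\mathbf H)$ as closed subgroups of $GL(\mathfrak h)$, so that $\mathfrak h\subset\operatorname{End}(\mathfrak h)$. Matrix entries refer to a Chevalley basis. Call $\mathbf H$ **special** if $\operatorname{char}k=2$ and the type is $B_n$, $C_n$ ($n\ge2$) or $F_4$, or if $\operatorname{char}k=3$ and the type is $G_2$. The following facts are standard; see [P, §1] and [BT, §3].

- The module $\mathfrak h$ has a unique simple submodule $\mathfrak s$, generated by the short root spaces (all root spaces if there is one root length). The morphism $\operatorname{Aut}(\mathbf H)\to PGL(\mathfrak s)$ is finite and injective on $k$-points.
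- If $\mathbf H$ is not special, it acts trivially on $\mathfrak h/\mathfrak s$. We then put $\mathfrak n=\mathfrak h$.
- If $\mathbf H$ is special, there are isogenies $\psi:\mathbf H\to\mathbf H'$ and $\psi':\mathbf H'\to\mathbf H$ over $\mathbf F_p$, with $\mathbf H'$ adjoint of the dual type and $\psi'\psi$ the Frobenius. If the two types agree, we may take $\psi'=\psi$. We put $\mathfrak n=\ker d\psi$. Its non-zero weights are the short roots.

In all cases, $\mathbf H$ acts trivially on $\mathfrak n/\mathfrak s$.

**Lemma 2.1.** *Two homomorphisms $\Gamma\to\mathbf H(k)$ with Zariski dense images and the same character on $\mathfrak s$ are conjugate under a unique element of $\operatorname{Aut}(\mathbf H)(k)$. If $\mathbf H$ is special, this element lies in $\mathbf H(k)$.*

*Proof.* The representations on $\mathfrak s$ are irreducible, so they are conjugate by an element of $GL(\mathfrak s)$. This element normalises the image of $\mathbf H$. It acts on that image as an inner automorphism composed with a diagram symmetry, and both lift to $\mathbf H$. Special types have no diagram symmetries. Uniqueness follows from density. ∎

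**Lemma 2.2.** *Let $\pi:\Gamma\to\mathbf H(k)$ have Zariski dense image. Every non-trivial subgroup of $\operatorname{Aut}(\mathbf H)(k)$ normalised by $\pi(\Gamma)$ meets $\mathbf H(k)$ in a Zariski dense subgroup. If $N_1,\dots,N_m\unlhd\Gamma$ and $\pi(\bigcap N_i)$ is virtually solvable, then $\pi$ kills some $N_i$.*

*Proof.* The group $\mathbf H(k)$ is simple and has trivial centraliser in $\operatorname{Aut}(\mathbf H)(k)$. This gives the first assertion. If no $N_i$ is killed, their iterated commutator subgroup has dense image, and it lies in $\bigcap N_i$. ∎

**Lemma 2.3.** *Let $X\subset\operatorname{End}(\mathfrak h)$ be a closed subvariety containing $1$, and let $\ell$ be a linear form vanishing on $T_1X$. On $X$, the function $\ell(x-1)$ is a polynomial in $x-1$ whose terms all have degree at least $2$.*

*If $\mathbf H$ is special and $\ell$ vanishes on $\mathfrak n$, then on $\mathbf H$ the function $\ell(x-1)$ is such a polynomial plus a linear form in $\psi(x)-1$.*

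*Both statements hold over any field of definition of the data.*

*Proof.* In the first case, $\ell$ is the linear part of a polynomial vanishing on $X$. In the second, write $\ell|_{\mathfrak h}=\ell'\circ d\psi$. Then $\ell(x-1)-\ell'(\psi(x)-1)$ vanishes to second order at $1\in\mathbf H$. ∎

### 2.2. Simple representations

A **simple representation** of a profinite group is a continuous homomorphism $\pi$ to a group $\mathbf H(k)$ as above, where $k$ is a complete, algebraically closed, non-Archimedean valued field and the image is a Zariski dense pro-$p$ group. We write $d(\pi)=\dim\mathbf H$, and $\chi_\pi$ for the character of $\mathfrak s=\mathfrak s_\pi$.

Over an Archimedean field, every profinite linear group is finite. Over a non-Archimedean field, the congruence filtration shows that an infinite one is virtually pro-$p$, where $p>0$ is the residue characteristic. So let $\varphi$ be a continuous representation over a valued field, with Zariski closure $\mathbf L$. The adjoint simple quotients of $\mathbf L^\circ$ give simple representations of an open subgroup, which we call the **simple quotients** of $\varphi$. The intersection of their kernels has solvable image under $\varphi$.

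A Noetherian profinite domain embeds continuously in a valued field: if it is infinite, use a discrete valuation ring dominating it.

**Lemma 2.4.** *Let $U\le GL_n(A)$ be as in Theorem 1.1. Some open subgroup of $U$ has finitely many simple representations, each with $d\le n^2$, whose kernels have solvable intersection.*

*Proof.* Case (a) follows from the preceding discussion. In case (b), reduce modulo the finitely many minimal primes. The kernel of this reduction is nilpotent, so case (a) applies.

In case (c), write $A=A_p\times A'$, with $A_p$ pro-$p$ and $A'$ of order prime to $p$. The image of $U$ in $GL_n(A')$ embeds in a product of $p$-groups that are linear of degree $n$ over finite fields. By Zassenhaus's bound on derived length, it is solvable. Let $J$ be the radical of $A_p$. The image of $U$ in $GL_n(A_p/J)$ is finitely generated, nilpotent and of finite exponent, so it is finite. An open subgroup of $U$ therefore maps into $1+M_n(J)$. The entries of its finitely many generators topologically generate a quotient of some $\mathbf Z_p[[X_1,\dots,X_s]]$. Now apply (b). ∎

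Let $\pi$ be a simple representation of a pro-$p$ group $\Gamma$, and let $\Lambda=\mathbf Z_p[[\Gamma]]$. Choose a $\Gamma$-invariant ultrametric norm on $\mathfrak h$, give $\operatorname{End}(\mathfrak h)$ the operator norm, and put $|x|_\pi=\|\pi(x)-1\|$. Conjugation makes $\operatorname{End}(\mathfrak h)$ a $\Lambda$-module, on which every element of $\Lambda$ has norm at most $1$. The letter $C$ denotes constants that may change from line to line. We use three facts.

**(N1)** Suppose a family of linear maps on $\mathfrak h$ has as common kernel a $\Gamma$-submodule not containing $\mathfrak s$. Then that kernel is zero. So finitely many members $f_j$ satisfy $\max_j\|f_jX\|\ge\|X\|/C$ for all $X\in\mathfrak h$.

**(N2)** By Lemma 2.3, $\pi(x)-1$ is within distance $C|x|_\pi^2$ of $\mathfrak h$.

**(N3)** Let $N$ be a closed normal subgroup on which $|\cdot|_\pi\le\delta<1$. If $x\in N$, $r\in\Lambda$, and $x'\in N$ represents $r\cdot x$ in the $\Lambda$-module $N/\overline{[N,N]}$, then
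$$\|\pi(x')-1-r\cdot(\pi(x)-1)\|\le\delta^2.$$
Indeed, modulo elements of norm at most $\delta^2$, the map $x\mapsto\pi(x)-1$ is a continuous equivariant homomorphism.

## 3. Trace rings

Let $\Gamma$ be a finitely generated pro-$p$ group with fixed topological generators. Let $\varphi:\Gamma\to GL_n(k)$ be continuous, with $k$ as in §2.2 and of residue characteristic $p$.

We use Shirshov's theorem [Ro, Chapter 4] in the following form. *If $T\subset k$ is a subring, and all words of length at most $2n$ in finitely many elements of $M_n(k)$ are integral over $T$, then the $T$-algebra generated by these elements is a finite $T$-module.*

For each word $w$ of length at most $2n$ in the generators, take the characteristic polynomial of left multiplication by $\varphi(w)$ on $M_n(k)$. Let $T(\varphi)$ be the closed subring of $k$ generated by the coefficients of these polynomials. All eigenvalues are congruent to $1$ modulo the maximal ideal, so $T(\varphi)$ is a quotient of some $\mathbf Z_p[[X_1,\dots,X_s]]$. The $T(\varphi)$-algebra generated by the images of the generators is a finite module. It is therefore compact and contains $\varphi(\Gamma)$. In particular, all eigenvalues of $\varphi(\Gamma)$ are integral over $T(\varphi)$. Put
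$$\kappa(\varphi)=\dim T(\varphi)\qquad\text{(Krull dimension).}$$

**Lemma 3.1.** *Let $\varphi'$ be obtained from $\varphi$ by changing generators, by restricting to an open subgroup, or, when the Zariski closure is connected, by composing with an algebraic representation with finite kernel. Then $T(\varphi)T(\varphi')$ is finite over both $T(\varphi)$ and $T(\varphi')$. Hence $\kappa(\varphi)=\kappa(\varphi')$.*

*Proof.* Each eigenvalue occurring in one representation has a positive power that is a product of eigenvalues occurring in the other. So the finitely many topological generators of either ring are integral over the other ring. Adjoining them gives a finite, hence closed, extension. ∎

**Lemma 3.2.** *Assume $\varphi$ is irreducible, and let $\mathcal R$ be the image of $\Lambda$ in $M_n(k)$. There is a normal domain $B\subset k$, finite over $T(\varphi)$, with fraction field $F$, such that:*

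1. *$B\mathcal R$ is a finite $B$-module, and $F\mathcal R$ is a central simple $F$-algebra of degree $n$;*
2. *every non-zero two-sided ideal of $\mathcal R$ contains $yB\mathcal R$ for some non-zero $y\in B$.*

*The rings $B$ and $F$ are determined by the abstract ring $\mathcal R$, and $F$ is generated as a field by $\operatorname{tr}(\mathcal R)$.*

*Proof.* Put $T=T(\varphi)$ and $F_0=\operatorname{Frac}T$. The $F_0$-algebra $F_0\mathcal R$ is finite-dimensional and spans $M_n(k)$ over $k$, so it is simple. Let $F\subset k$ be its centre, and let $B$ be the integral closure of $T$ in $F$. By Nagata's theorem, $B$ is finite over $T$. This gives (1).

Let $m=n^2$, and consider the Capelli polynomial
$$f(x;y)=\sum_{\tau\in S_m}\operatorname{sgn}(\tau)\,y_0x_{\tau(1)}y_1\cdots x_{\tau(m)}y_m .$$
It does not vanish on $M_n(k)$. So the closed additive span $I$ of its values on $\mathcal R$ is a non-zero ideal of $\mathcal R$. If $L_a$ denotes left multiplication by $a\in\mathcal R$, then alternation gives
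$$f\big((X-a)x_1,\dots,(X-a)x_m;y\big)=\det(X-L_a)\,f(x;y).$$
Comparing coefficients of $X$ shows that $TI\subset I$.

Let $J$ be a non-zero ideal of $\mathcal R$. Then $IJ\subset J$ is a non-zero ideal and a $T$-module. Since $F_0IJ=F_0\mathcal R$, it contains a non-zero $y_1\in T$. Choose a non-zero $y_2\in T$ with $y_2B\mathcal R\subset T\mathcal R$. Then $y=y_1y_2$ satisfies (2).

Finally, the centre $Z$ of $\mathcal R$ satisfies $yB\subset Z\subset B$ for some $y\neq0$. So $F=\operatorname{Frac}Z$, and $B$ is the complete integral closure of $Z$. The trace maps $F\mathcal R$ onto $F$, and $z=\operatorname{tr}(zr)/\operatorname{tr}(r)$ whenever $z\in Z$, $r\in\mathcal R$ and $\operatorname{tr}(r)\neq0$. ∎

## 4. Rigidity of compact Zariski dense subgroups

For a simple representation, the **trace field** is the field $F$ that Lemma 3.2 attaches to the action on $\mathfrak s$. We order pairs lexicographically.

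**Theorem 4.1.** *Let $\rho$ and $\pi$ be simple representations of a finitely generated pro-$p$ group $\Gamma$, with $\ker\rho\le\ker\pi$. Then*
$$(d(\pi),\kappa(\pi))\le(d(\rho),\kappa(\rho)).$$
*If equality holds, there is an isomorphism $\sigma$ of trace fields such that $\chi_\pi=\sigma\circ\chi_\rho$, or else $\rho$ takes values in a special group and $\chi_\pi=\sigma\circ\chi_{\psi\rho}$.*

The proof has two cases. If $\pi$ kills a congruence subgroup for $\rho$, we specialise $\rho$ and use induction. Otherwise we show that $\pi$ shrinks the congruence subgroups exponentially fast. We then show that this forces $\rho$ and $\pi$ to satisfy the same linear relations.

*Proof.* We use induction on $(d(\rho),\kappa(\rho))$. We may assume that $\rho:\Gamma\to\mathbf H(k)$ is injective. Put $\rho_1=\rho$, and put $\rho_2=\psi\rho$ if $\mathbf H$ is special. The index $\nu$ takes the value $1$, or the values $1,2$ in the special case. Let $\mathcal R_\nu,B_\nu,F_\nu$ be given by Lemma 3.2 for $\mathfrak s_\nu$. Let $\chi_\nu$ be the character of $\mathfrak s_\nu$, and let $\mathfrak a_\nu\subset\Lambda$ be its annihilator.

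Let $\Omega$ be the algebraic closure of $F_1$ in $k$. The representation on $\mathfrak s_1$ has a model over $\Omega$. The Zariski closure of this model is conjugate to the image of $\mathbf H$ over $k$, hence over $\Omega$. As in Lemma 2.1, we may thus apply an automorphism of $\mathbf H$ and assume that $\rho(\Gamma)\subset\mathbf H(\Omega)$.

Let $K/F_1$ be a finite extension containing the entries of the generators, and let $\mathcal O$ be the integral closure of $B_1$ in $K$. By §3, each $\rho_\nu(\Gamma)$ lies in a finite $\mathcal O$-module of matrices over $K$. Moreover $B_\nu=\mathcal O\cap F_\nu$, and $\mathcal O$ is finite over $B_\nu$. Choose $\Gamma$-stable reflexive $\mathcal O$-lattices $\mathcal L_\nu\subset\mathfrak h_\nu(K)$, and put $\mathcal L=\bigoplus\mathcal L_\nu$. For non-zero $y\in\mathcal O$, define
$$\Gamma(y)=\{x\in\Gamma:(x-1)\mathcal L\subset y\mathcal L\}.$$

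**Claim 1.** *If $\pi$ kills some $\Gamma(y)$, then $(d(\pi),\kappa(\pi))<(d(\rho),\kappa(\rho))$.*

Let $P$ be a height one prime containing $y$. Then $\mathcal L_P$ is free over the discrete valuation ring $\mathcal O_P$. Let $\varphi_P$ be the action on $\mathcal L_P/P\mathcal L_P$. It is a continuous representation over a valued field containing $\mathcal O/P$.

Let $N$ be the intersection of the kernels of the finitely many $\varphi_P$. A reflexive lattice is the intersection of its height one localisations, so a term of the lower central series of $N$ lies in $\Gamma(y)$. Hence $\pi(N)$ is nilpotent. By Lemma 2.2, on an open subgroup, $\pi$ kills the kernel of a simple quotient $\rho'$ of some $\varphi_P$.

The Zariski closure of $\varphi_P(\Gamma)$ has dimension at most $d(\rho)$. Indeed, its Hilbert function is the rank of the matrix of values of monomials on $\Gamma$, and ranks cannot increase under reduction. So $d(\rho')\le d(\rho)$. If these are equal, Lemma 3.1 gives $\kappa(\rho')=\kappa(\varphi_P)$. The ring $T(\varphi_P)$ is the image in $\mathcal O/P$ of the domain $T(\bigoplus\rho_\nu)$, over which $\mathcal O$ is finite. It is therefore a proper quotient of that domain, and $\kappa(\rho')<\kappa(\rho)$. The induction hypothesis, applied to $\rho'$, proves the claim.

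From now on we assume that **$\pi$ kills no $\Gamma(y)$**. Let $\mathfrak a_\pi\subset\Lambda$ be the annihilator of $\mathfrak s_\pi$.

**Claim 2.** *The ideal $\mathfrak a_\nu$ is not properly contained in $\mathfrak a_\pi$, nor in $\mathfrak a_{3-\nu}$ in the special case.*

Let $\mathfrak c$ be an ideal properly containing $\mathfrak a_\nu$. Its image in $\mathcal R_\nu$ contains $yB_\nu\mathcal R_\nu$ for some $y\ne0$. Apply the Artin–Rees lemma to $B_\nu\mathcal R_\nu\subset\operatorname{End}_{\mathcal O}(\mathcal L_\nu\cap\mathfrak s_\nu)$. For large $j$, it gives $x-1\in\mathfrak c$ for all $x\in\Gamma(y^j)$. If $\mathfrak c$ is $\mathfrak a_\pi$ or $\mathfrak a_{3-\nu}$, then $\pi$ kills $\Gamma(y^j)$, a contradiction.

Choose $t\in\Gamma$ such that $\pi(t)\ne1$ and $\rho(t)$ is semisimple, with no root taking the value $1$ on it. To see that $t$ exists, note that the condition on $\rho(t)$ is Zariski open and non-empty. Given $x\notin\ker\pi$, some $u\in\Gamma$ is such that both $u$ and $xu$ satisfy it, and one of these lies outside $\ker\pi$.

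Put $\mathbb O=\prod_\nu\mathcal O$, and let $\mathcal R$ be the image of $\Lambda$ in $\prod_\nu\mathcal R_\nu$. *Regular* means "not a zero divisor".

**Claim 3.** *There is a Noetherian subring $B\subset\mathbb O$, over which $\mathbb O$ is finite, with the following properties.*

- *Some regular $z\in B$ satisfies $zB\mathcal R\subset\mathcal R$. Also $B\cap z'\mathbb O=z'B$ for all regular $z'\in B$.*
- *Every regular element of $\mathbb O$ divides a regular $b\in B$ whose components $b_\nu$ are non-units. In the special case, $b$ can be chosen so that*
$$b_1^4\mid b_2^3\qquad\text{and}\qquad b_2^4\mid b_1^{3p}.\tag{1}$$

If $\mathbf H$ is not special, take $B=B_1$. This ring is infinite, since $\chi_1$ takes infinitely many values.

Assume $\mathbf H$ is special. By Lemma 2.1, every $F_1$-automorphism of $\Omega$ carries $\rho_1$ to a conjugate, and so fixes $\chi_2$. Hence $\chi_2(\Gamma)$ lies in the closed ring $\mathcal O\cap F_1^{1/q}$, for some power $q$ of $p$. It follows that $B_2^q\subset B_1$, where $B_2^q$ is the set of $q$-th powers.

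Suppose first that $\mathfrak a_1\ne\mathfrak a_2$. By Claim 2, these ideals are incomparable, so $\mathcal R$ contains a product of non-zero ideals of $\mathcal R_1$ and $\mathcal R_2$. Take $B=B_1\times B_2$ and $b=(y^2,y^3)$, where $y$ is the $q$-th power of a sufficiently divisible non-zero non-unit of $B_2$.

Suppose next that $\mathfrak a_1=\mathfrak a_2$. The isomorphism $\mathcal R_1\cong\mathcal R_2$ induces $\sigma:F_1\to F_2$ with $\sigma(B_1)=B_2$, and $\sigma$ matches characteristic polynomials. Extend it to an automorphism of $\Omega$. Counting the eigenvalues of $t$ different from $1$ shows that $\mathbf H$ and $\mathbf H'$ have equally many short roots. So they have the same type. By Lemma 2.1, $\sigma\rho_1$ is conjugate to $\rho_2$. Applying $\psi$, we find that $\sigma\rho_2$ is conjugate to the Frobenius twist of $\rho_1$. Thus $\sigma^2\chi_1=\chi_1^p$.

The map $\sigma$ is continuous on $B_1$, being an isomorphism of complete Noetherian local rings. It is continuous on $B_2$ because $B_2^q\subset B_1$. So $\sigma^2$ is the Frobenius on $\operatorname{tr}(\mathcal R_1)$, and hence on $F_1$. Take $B=\{(y,\sigma y):y\in B_1\}$ and
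$$b=\big(y^3\sigma(y)^2,\ \sigma(y)^3y^{2p}\big),$$
where $y$ is the $q$-th power of a sufficiently divisible non-zero non-unit of $B_1$. Then $\sigma(y)\in B_1$, so $b\in B$.

In both cases (1) is immediate. The other assertions follow from Lemma 3.2 and the equalities $B_\nu=\mathcal O\cap F_\nu$. This proves the claim.

We now set up the congruence filtration. Write $\mathfrak h,\mathfrak n,\mathfrak s$ for the direct sums over $\nu$ of the corresponding $K$-spaces. Put
$$\mathcal D=\prod_\nu\operatorname{End}_K(\mathfrak h_\nu(K)),\qquad\mathcal A=\prod_\nu\operatorname{End}_{\mathcal O}(\mathcal L_\nu).$$
We regard $\Gamma$ as a subgroup of $\mathcal A^\times$. The ring $\Lambda$ acts on $\mathcal D\supset\mathfrak h$ by conjugation and preserves $\mathcal A$.

Let $\theta=t^{-1}-1\in\Lambda$. It acts semisimply on $\mathfrak h$. Put
$$\mathfrak m=\theta\mathfrak n=\mathfrak n\cap\theta\mathfrak h\subset\mathfrak s.$$
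Let $\omega\in\operatorname{End}(\mathfrak s)$ be inverse to $\theta$ on $\mathfrak m$ and zero on $\ker\theta$. It is a polynomial in $\theta$ over the total ring of fractions of $B$. Let $\lambda:\mathcal D\to\mathfrak m$ be an $\mathbb O$-linear projection that equals $\omega\theta$ on $\mathfrak n$. Then $\mathcal M=\lambda(\mathcal A)$ is a finite $B$-module.

Let $W$ be the variety of those $w$ for which $tw$ is conjugate to $t$ in $\mathbf H$ (in $\mathbf H\times\mathbf H'$ in the special case). Since $t$ is semisimple, $W$ is closed and smooth, with $T_1W=\theta\mathfrak h$.

Choose $b$ as in Claim 3, so divisible that
$$b\mathcal M+b\,\omega\mathcal M\subset\mathcal A,\qquad bB\omega+bB\omega^2\subset\mathcal R.\tag{2}$$
We also require $b$ to clear the finitely many denominators arising from Lemma 2.3, applied to equations for the subspaces $\mathfrak n$ and $\mathfrak m$ of $\mathcal D$. These denominators do not depend on $b$.

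Write $O(j)$ for an element of $b^{\lceil j\rceil}\mathcal A$, and put $\Gamma_i=\{x\in\Gamma:x-1=O(i)\}$. These closed normal subgroups have trivial intersection, and $\pi$ kills none of them.

**Claim 4.** *Let $i$ be large and $x\in\Gamma_i$.*

- *(a) We have $x-1\in\mathfrak n+O(5i/4)$. If $x\in W$, then $x-1=\lambda(x-1)+O(5i/4)$.*
- *(b) Suppose $x$ lies in a closed normal subgroup $N$, and $\xi\in bB\cup\{b\omega\}$. Then there is $x'\in\overline{[N,\Gamma]}\cap\Gamma_i$ with $x'-1=\xi\lambda(x-1)+O(5i/4)$.*

Apply Lemma 2.3. Up to a fixed denominator, the polynomial terms are divisible by $b^{2i}$. In the special case there are also linear terms. In the first component they are linear in $\rho_2(x)-1$, hence divisible by $b_2^i$. In the second they are linear in the Frobenius twist of $\rho_1(x)-1$, hence divisible by $b_1^{pi}$. By (1), all these terms are $O(4\lfloor i/3\rfloor-1)$. So $x-1$ is this close to $\mathfrak n$, and to $\mathfrak n\cap\theta\mathfrak h=\mathfrak m$ if $x\in W$. This gives (a) for large $i$.

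For (b), use (2) to choose $r_0\in\Lambda$ acting on $\mathfrak s$ as $\xi\omega$. Then $r=r_0\theta$ acts on $\mathfrak n$ as $\xi\lambda$. Both $r$ and $\xi\lambda$ preserve $\mathcal A$, so (a) gives
$$r\cdot(x-1)=\xi\lambda(x-1)+O(5i/4).$$
The map $x\mapsto x-1$ embeds the $\Lambda$-module $\Gamma_i/\Gamma_{2i}$ in $b^i\mathcal A/b^{2i}\mathcal A$. The image of $\overline{[N,\Gamma]}\cap\Gamma_i$ in $\Gamma_i/\Gamma_{2i}$ is a submodule containing $\theta\cdot x$. It therefore contains $r\cdot x$, which proves (b).

Let $\gamma_j$ denote the terms of the closed lower central series of $\Gamma$.

**Claim 5.** *There is $i_1$ such that $W\cap\Gamma_i\subset\gamma_{i-i_1}$ for all $i>i_1$.*

For large $i$, put
$$X_i=\{x\in\Gamma_{i-1}:\lambda(x-1)\in b^i\mathcal M\},\qquad \ell_i(x)=b^{-i}\lambda(x-1)\bmod b\mathcal M.$$
Then $X_i$ is a subgroup containing $\Gamma_i$, and $\ell_i:X_i\to\mathcal M/b\mathcal M$ is a homomorphism. Let $L_i$ be its image.

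Given $x\in X_i\cap\gamma_j$ and $\beta\in B$, Claim 4(b) provides $x'\in\gamma_{j+1}$ with
$$x'-1=b\beta\lambda(x-1)+O(i+2).$$
By (2), $x'\in X_{i+1}$, and $\ell_{i+1}(x')=\beta\ell_i(x)$. So the $B$-submodule generated by $L_i$ lies in $L_{i+1}$. Since $\mathcal M/b\mathcal M$ is Noetherian, there is $i_1$ such that $L_i$ is a fixed module $L$ for all $i\ge i_1$. Taking $\beta=1$ repeatedly gives
$$\ell_i(X_i\cap\gamma_{i-i_1+1})=L\qquad(i\ge i_1).\tag{3}$$

Now let $w\in W\cap X_i$ with $i>i_1$, where $i_1$ is enlarged if necessary. By (3), there is $x\in X_{i-1}\cap\gamma_{i-i_1}$ with $\ell_{i-1}(x)=\ell_i(w)$. Claim 4(b) gives $y\in\gamma_{i-i_1}\cap\Gamma_{i-2}$ with
$$y-1=b\,\omega\lambda(x-1)+O(i+2).$$
Define $w'\in W\cap\Gamma$ by $tw'=y^{-1}twy$. Using Claim 4(a), we obtain
$$
\begin{aligned}
w'-1&=(w-1)-\theta\cdot(y-1)+O(2i-4)\\
&=\lambda(w-1)-b\lambda(x-1)+O(i+2)\ \in\ b^{i+1}\mathcal M+b^{i+2}\mathcal A .
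\end{aligned}
$$
So $w'\in W\cap X_{i+1}$, and $w'\equiv w$ modulo $\gamma_{i-i_1}$. Iterating gives a sequence that tends to $1$ and stays in the closed coset $w\gamma_{i-i_1}$. Hence $w\in\gamma_{i-i_1}$, as claimed.

Put $\delta_i=\max\{|x|_\pi:x\in\Gamma_i\}$. Then $\delta_i>0$ and $\delta_i\to0$.

**Claim 6.** *We have $\delta_i\le C\eta^i$ for some $\eta<1$.*

Let $\mathfrak I\subset\Lambda$ be the augmentation ideal. Some power of $\mathfrak I$ acts on $\mathfrak h_\pi$ with norm at most $1/2$, and $\gamma_j-1\subset\overline{\mathfrak I^j}$. So $|\cdot|_\pi\le C\eta^j$ on $\gamma_j$, for some $\eta<1$.

If $x\in\Gamma_i$, then $t^{-1}x^{-1}tx\in W\cap\Gamma_i$. By Claim 5, every conjugate $t'$ of $t$ therefore centralises $\Gamma_i$ modulo $\gamma_{i-i_1}$. Hence
$$\|(t'-1)\cdot(\pi(x)-1)\|\le C\eta^i\qquad(x\in\Gamma_i).$$
Since $\pi(t)\ne1$, (N1) applies to the maps $t'-1$. Together with (N2), it gives $\delta_i\le C(\eta^i+\delta_i^2)$. The claim follows.

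**Claim 7.** *We have $\mathfrak a_\pi=\mathfrak a_\nu$ for some $\nu$.*

Put $\mathfrak a=\bigcap\mathfrak a_\nu$, and suppose that $\mathfrak a\not\subset\mathfrak a_\pi$. The ideal $\mathfrak a\mathfrak I$ kills $\mathfrak n$, because $\mathfrak I\mathfrak n\subset\mathfrak s$. It does not kill $\mathfrak s_\pi$.

Let $i$ be large, and take $x\in\Gamma_i$ with $|x|_\pi=\delta_i$. By (N1) and (N2), some $r\in\mathfrak a\mathfrak I$ satisfies $\|r\cdot(\pi(x)-1)\|\ge\delta_i/C$. Let $x'\in\Gamma_i$ represent $r\cdot x$ in $\Gamma_i/\overline{[\Gamma_i,\Gamma_i]}$. By (N3), $|x'|_\pi\ge\delta_i/C$. On the other hand, Claim 4(a) gives
$$x'-1=r\cdot(x-1)+O(2i)=O(5i/4).$$
So $\delta_{\lceil5i/4\rceil}\ge\delta_i/C$ for all large $i$. Iterating gives a polynomial lower bound for $\delta_i$ along an infinite sequence, which contradicts Claim 6.

Hence $\mathfrak a\subset\mathfrak a_\pi$. The ideal $\mathfrak a_\pi$ is prime, so it contains some $\mathfrak a_\nu$. Claim 2 gives equality.

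We can now conclude. The images of $\Lambda$ acting on $\mathfrak s_\pi$ and on $\mathfrak s_\nu$ are isomorphic. By Lemma 3.2, the isomorphism extends to the central simple algebras, and it matches the rings $B$ and the reduced traces. Thus $\kappa(\pi)=\kappa(\rho)$ and $\chi_\pi=\sigma\circ\chi_\nu$. Over algebraic closures of the trace fields, the two matrix groups differ by a field isomorphism and a conjugation. So $d(\pi)=d(\rho)$. Together with Claim 1, this proves the theorem. ∎

**Corollary 4.2.** *Let $\rho:U\to\mathbf H(k)$ and $\pi$ be simple representations of a profinite group, with the same kernel. If $\rho(x)$ and $\rho(y)$ are conjugate in $\mathbf H(k)$, then $\chi_\pi(x)=\chi_\pi(y)$.*

*Proof.* We may assume that both representations are injective, so that $U$ is pro-$p$. Each of them is Zariski dense on some finitely generated subgroup. Indeed, choose such a subgroup whose Zariski closure has maximal dimension. The identity component of that closure is normalised by $U$. If it were trivial, $U$ would be a locally finite linear $p$-group, hence solvable.

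So $x$ and $y$ lie in a finitely generated closed subgroup on which $\rho$ and $\pi$ are both simple. Apply Theorem 4.1 in both directions. Equality holds, and the result follows because $\chi_\rho$ and $\chi_{\psi\rho}$ take the same values at $x$ and $y$. ∎

## 5. The global structure

### 5.1. Unbounded representations

A subset of $\operatorname{Aut}(\mathbf H)(k)$ is bounded if and only if its conjugation action on $\operatorname{End}(\mathfrak s)$ is bounded. A Zariski dense subgroup of $\mathbf H(k)$ spans $\operatorname{End}(\mathfrak s)$. This gives:

**(B)** The normaliser in $\operatorname{Aut}(\mathbf H)(k)$ of a bounded Zariski dense subgroup of $\mathbf H(k)$ is bounded.

**Proposition 5.1.** *Let $G$ be a t.d.l.c. group, and let $\pi:G\to\operatorname{Aut}(\mathbf H)(k)$ be a homomorphism restricting to a simple representation of a compact open subgroup $U$. If $\pi(G)$ is unbounded, then $G$ has a continuous representation over a local field with the same kernel and the same bounded subsets as $\pi$.*

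*Proof.* Take a sequence of elements $x\in U$ with $0<\delta=|x|_\pi\to0$. We first arrange that
$$\operatorname{dist}(\pi(x)-1,\mathfrak n)\le C\delta^{4/3}.\tag{4}$$
If $\mathbf H$ is not special, this follows from (N2). Otherwise put $\delta'=|x|_{\psi\pi}$. By Lemma 2.3, the relevant distances for $\pi$ and $\psi\pi$ are at most $C(\delta^2+\delta')$ and $C(\delta'^2+\delta^p)$ respectively. Either $\delta'\le\delta^{4/3}$ or $\delta^p\le\delta'^{4/3}$. So (4) holds after passing to a subsequence and, if necessary, replacing $\pi$ by $\psi\pi$.

Put $U(\varepsilon)=\{u\in U:|u|_\pi\le\varepsilon\}$. We next show that, for some $e>0$,
$$[U:U(\varepsilon)]\le C\varepsilon^{-e}\qquad(0<\varepsilon<1).\tag{5}$$
The group $\pi(G)\cap\mathbf H(k)$ is unbounded and irreducible on $\mathfrak s$, so its traces on $\mathfrak s$ are unbounded. Hence some $g\in G$ has an eigenvalue of absolute value greater than $1$ on $\mathfrak s$. Let $f$ be the projection of $\operatorname{End}(\mathfrak h)$ onto the sum of the generalised eigenspaces of $g$ for eigenvalues of absolute value greater than $1$. There is $\eta<1$ such that
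$$\|f(\pi(u)-1)\|\le C\eta^j\qquad\text{for all }u\in U_j:=U\cap g^{-j}Ug^j .$$
By (N1), finitely many of the maps $X\mapsto f(v\cdot X)$, with $v\in U$, control the norm on $\mathfrak h$. By (N2), every $u$ in the intersection of the corresponding groups $v^{-1}U_jv$ satisfies $|u|_\pi\le C(\eta^j+|u|_\pi^2)$. If $u$ also lies in a fixed small open subgroup, then $|u|_\pi\le C\eta^j$. Since $[U:U_j]\le[U:U_1]^j$, this proves (5).

Let $\mathcal R$ be the image of $\Lambda=\mathbf Z_p[[\pi(U)]]$ in $\operatorname{End}(\mathfrak s)$. Its centre $Z$ is a compact subring of $k$. Posner's theorem [Ro, Chapter 1] says that the central localisation of a prime ring with a polynomial identity is central simple. So $\operatorname{Frac}(Z)\mathcal R$ has dimension $(\dim\mathfrak s)^2$ over $\operatorname{Frac}Z$. In particular $\operatorname{Frac}Z$ contains $\chi_\pi(U)$, and $Z$ is infinite. Hence $Z$ contains the valuation ring of a local field $k_0\subset k$, namely $\mathbf Q_p$ or some $\mathbf F_p((\varpi))$.

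Take $x$ from our sequence, and take $X\in\mathfrak n$ within $C\delta^{4/3}$ of $\pi(x)-1$. By (N1), there is $v\in U$ such that $Y=(v-1)\cdot X$ has norm at least $\delta/C$. Note that $Y\in\mathfrak s$. For $\beta\in Z$, choose $r_\beta\in\Lambda$ acting on $\mathfrak s$ as $\beta$. Applying (N3) to $r_\beta(v-1)$ gives $y_\beta\in U$ with
$$\|\pi(y_\beta)-1-\beta Y\|\le C\delta^{4/3}.$$
If $y_\beta$ and $y_{\beta'}$ agree modulo $U(\delta^{4/3})$, then $|\beta-\beta'|\le C\delta^{1/3}$. By (5), $Z$ is therefore covered by at most $C\varepsilon^{-4e}$ balls of radius $\varepsilon$, for arbitrarily small values of $\varepsilon$.

If $Z$ contains $s$ elements linearly independent over $k_0$, such a cover needs at least a constant times $\varepsilon^{-as}$ balls, where $a>0$ depends only on the valued field $k_0$. So $s$ is bounded, and $k_1=k_0Z$ is a local field.

The algebra $D=k_1\mathcal R$ has dimension $(\dim\mathfrak s)^2$ over $k_1$. By irreducibility, it is spanned over $k_1$ by $\pi(V)$, for every open $V\le U$. So $\pi(G)$ normalises $D$. The conjugation action on $D$ is the required representation. ∎

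### 5.2. Proof of the main theorem

We need the following known results.

**Theorem 5.2** ([CS, Theorem 1.1 and Proposition 2.1]). *Let $N$ be a t.d.l.c. group with a compact open subgroup that is linear over a local field. Then $N$ has closed characteristic subgroups $R_N\le N_0$, with $R_N$ locally solvable and $N_0$ open of finite index, with the following property. If $N_0/R_N$ is non-trivial, it has a non-trivial closed normal subgroup that is either compact and hereditarily just-infinite, or a topologically simple algebraic group over a local field.*

*Moreover, every continuous homomorphism from a topologically simple algebraic group over a local field to a locally compact group is a closed map.*

The last assertion is due to Burger and Mozes.

*Proof of Theorem 1.1.* By Lemma 2.4, we may shrink $U$ so that it has simple representations $\pi_i:U\to\mathbf H_i(k_i)$, for $1\le i\le m$, with $Q=\bigcap\ker\pi_i$ solvable. By Lemma 2.2, $Q\cap V$ is the largest solvable normal subgroup of each open $V\le U$. Hence
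$$R=\{g\in G:[g,V]\subset Q\text{ for some open }V\le U\}$$
is a characteristic subgroup. By Zariski density, $R\cap U=Q$. So $R$ is closed and locally solvable, and no non-trivial element of $G/R$ centralises an open subgroup.

We may now replace $G$ by $G/R$, so that $Q=1$. After discarding redundant representations, we may also assume that $N_i=\bigcap_{j\ne i}\ker\pi_j$ is non-trivial for each $i$.

**Claim 1.** *For every $\alpha\in\operatorname{Aut}(G)$ and every $i$, there is $j$ such that $\pi_i\alpha$ and $\pi_j$ have the same kernel on some open subgroup.*

Write $\pi\preceq\pi'$ if $\ker\pi\le\ker\pi'$ on some open subgroup. By Lemma 2.2, there are $j$ and $h$ with $\pi_j\preceq\pi_i\alpha$ and $\pi_h\preceq\pi_j\alpha^{-1}$. Then $\pi_h\alpha\preceq\pi_j\preceq\pi_i\alpha$, so $\pi_h\preceq\pi_i$. If $h\ne i$, then $\pi_i$ kills an open subgroup of $N_i$. This is impossible, since $\pi_i(N_i)$ is Zariski dense. So $h=i$, and the claim follows.

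**Claim 2.** *There is a characteristic subgroup $G_1\ge U$ to which each $\pi_i$ extends as a continuous homomorphism $G_1\to\operatorname{Aut}(\mathbf H_i)(k_i)$. The kernels of the extensions intersect trivially.*

Let $G_1$ be the group of elements whose conjugation action fixes the germ at $1$ of $\chi_{\pi_i\alpha}$, for all $i$ and all $\alpha\in\operatorname{Aut}(G)$. It is characteristic. Let $u\in U$, and let $j$ be as in Claim 1. For $x$ near $1$, the elements $\pi_j(x)$ and $\pi_j(uxu^{-1})$ are conjugate in $\mathbf H_j(k_j)$. So Corollary 4.2 gives $u\in G_1$.

For $g\in G_1$, Lemma 2.1 provides a unique $a_g\in\operatorname{Aut}(\mathbf H_i)(k_i)$ such that $\pi_i(gxg^{-1})=a_g\pi_i(x)a_g^{-1}$ for $x$ near $1$. The map $g\mapsto a_g$ is a homomorphism extending $\pi_i$, so it is continuous. An element killed by all the extensions centralises an open subgroup, and is therefore trivial.

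This proves the claim, and with it (iv). We keep the notation $\pi_i$ for the extensions. Order them so that $\pi_i(G_1)$ is unbounded exactly for $i\le l$. For such $i$, let $\varphi_i$ be the representation over a local field given by Proposition 5.1.

**Claim 3.** *For $i\le l$, the subgroup $N=\bigcap_{j\ne i}\ker\pi_j$ of $G_1$ contains a closed normal subgroup $M_i$ of $G_1$ that is a topologically simple algebraic group over a local field.*

The representation $\varphi_i$ is injective on $N$, so Theorem 5.2 applies. The group $R_N\cap U$ is virtually solvable and normal in $N_i=N\cap U$. By Lemma 2.2, it is trivial. So $R_N$ is discrete, and each of its elements centralises an open subgroup of $N_i$. Zariski density then gives $R_N=1$.

Thus $N_0$ has a non-trivial closed normal subgroup $M_i$ that is compact or algebraic. By Lemma 2.2, $\pi_i(M_i)\cap\mathbf H_i(k_i)$ is Zariski dense. If $M_i$ were compact, (B) would show that $\pi_i(N_0)$ is bounded. As $N_0\unlhd G_1$, a second application of (B) would show that $\pi_i(G_1)$ is bounded. So $M_i$ is algebraic.

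Any other such normal subgroup of $N_0$ would commute with $M_i$, which density forbids. Hence $M_i$ is characteristic in $N_0$, and normal in $G_1$.

**Claim 4.** *For $i\le l$, let $Q_i$ be the closure of $\varphi_i(G_1)$. Then $\varphi_i(M_i)$ is closed and normal in $Q_i$, with profinite quotient.*

By Theorem 5.2, $\varphi_i$ maps $M_i$ homeomorphically onto a closed subgroup, which is then normal in $Q_i$. By Bruhat–Tits theory, $M_i$ has finitely many conjugacy classes of maximal compact subgroups, and these subgroups are open. Let $P$ be one of them. It contains a finite index subgroup of the non-trivial normal subgroup $M_i\cap U$ of $U$. So $\pi_i(P)$ is Zariski dense.

The normaliser of $\varphi_i(P)$ in $Q_i$ is open. It is therefore the closure of its intersection with $\varphi_i(G_1)$, which is bounded by (B). So this normaliser is compact. Its product with $\varphi_i(M_i)$ has finite index in $Q_i$, and the claim follows.

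To finish, consider the continuous homomorphism
$$G_1\longrightarrow\prod_{i\le l}Q_i/\varphi_i(M_i)\ \times\ \prod_{j>l}\pi_j(G_1).$$
By Claims 2 and 3, its kernel is $S=M_1\cdots M_l$. So $S$ is closed. The maps $\varphi_i$ identify it with the topological direct product of the $M_i$, which proves (ii).

For $j>l$, the bounded group $\pi_j(G_1)$ preserves a norm. Its congruence subgroups are open and normal, with trivial intersection. Together with Claim 4, this proves (iii). Finally, each $M_i$ is simple and non-discrete, so $S$ is the intersection of all open normal subgroups of $G_1$. Hence $S$ is characteristic. ∎

### 5.3. Corollaries

*Proof of Corollary 1.2.* We use the following facts from [W] and [CS, §3.3]. Elementary groups are stable under closed subgroups and quotients. Locally solvable groups are elementary. Non-discrete, compactly generated, topologically simple groups are not. Residually discrete t.d.l.c. groups are elementary, because their compactly generated open subgroups have compact open normal subgroups [CM, Corollary 4.1].

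We may therefore assume that $R=1$, and $G/S$ is elementary. The group $C_{G_1}(S)$ meets $S$ trivially, so it is residually discrete. Hence $C_G(S)$ is elementary. Conversely, $E$ contains no $M_i$, so it meets $S$ trivially and centralises it. Thus $E=C_G(S)$.

It follows that $E\cap G_1=\bigcap_{i\le l}\ker\varphi_i$. So the $\varphi_i$ embed the open subgroup $G_1E/E$ in a product of linear groups over local fields. They also show that the image of $S$ is closed and isomorphic to $S$. An element centralising this image has its commutators with $S$ in $E\cap S=1$, so it lies in $E$. ∎

*Proof of Corollary 1.3.* If $R=G$, then $G$ is locally solvable. A non-discrete, compactly generated, topologically simple t.d.l.c. group has no non-trivial abelian compact subgroup with open normaliser [CRW, Theorem 5.3]. So $G$ is not compactly generated.

Otherwise $R=1$ and $G_1=G$. A non-discrete topologically simple group is not residually discrete. Hence $S=G$, and $S$ has a single factor. ∎

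*Proof of Corollary 1.4.* Suppose that such a group embeds in $GL_n(A)$. We may assume that it has rank $2$. By Lemma 2.4, an open subgroup has simple representations $\rho_i$, with $d(\rho_i)\le n^2$, whose kernels have solvable intersection. A smaller open subgroup $\Gamma$ is free of large enough rank to map onto an open pro-$p$ subgroup of $PGL_{n+1}(\mathbf Z_p)$. This gives a simple representation $\pi$ of $\Gamma$ with $d(\pi)=n^2+2n$. By Lemma 2.2, $\pi$ kills the kernel of some $\rho_i|_\Gamma$. This contradicts Theorem 4.1. ∎

### 5.4. Examples

**Example 5.3.** Let $p$ be odd, and let $G$ be the kernel of $SL_2(\mathbf Z_p[[T]])\to SL_2(\mathbf F_p)$. This group embeds Zariski densely in $PGL_2$ over a valued field, so it has no non-trivial locally solvable closed normal subgroup.

Let $N$ be a non-trivial closed normal subgroup of an open subgroup of $G$. Some evaluation $T\mapsto a$, with $a\in p\mathbf Z_p$, does not kill $N$. By Lemma 2.2, this evaluation has infinite image and non-trivial kernel on $N$. So $N$ is not just-infinite. By Theorem 5.2, no open subgroup of $G$ is linear over a local field. Thus Theorem 1.1 covers groups outside the scope of [CS], and it cannot provide hereditarily just-infinite factors.

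**Example 5.4.** Let $G$ be the restricted product, over all primes $p$, of the groups $SL_2(\mathbf Q_p)/\{\pm1\}$ with respect to the images of $SL_2(\mathbf Z_p)$. The adjoint representation makes a compact open subgroup linear over $\widehat{\mathbf Z}$. In any series satisfying (i), (iii) and (iv), we would have $R=1$, and $S$ would contain all of the infinitely many simple factors. So the finiteness assumptions in (b) and (c) cannot simply be omitted.
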